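\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Out}{\mathsf{Out}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\Y}{\mathcal Y}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\K}{\mathcal K}
\newcommand{\wt}{\widetilde}
\newcommand{\bdy}{\partial}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title{Short fully irreducible elements in subgroups of $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

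\begin{document}
\maketitle

\begin{abstract}
For each $n\ge2$ there is a constant $K$ with the following property. Given any subset $\Omega$ of $\Out(F_n)$, either the group generated by $\Omega$ virtually fixes the conjugacy class of a proper, nontrivial free factor, or some product of at most $K$ elements of $\Omega$ is fully irreducible.
\end{abstract}

\tableofcontents

\section{Introduction}

Call a free factor of $F_n$ \emph{proper} if it is neither trivial nor equal to $F_n$. A subgroup $H<\Out(F_n)$ is \emph{fully irreducible} if the conjugacy class of every proper free factor has infinite $H$-orbit, and an element is fully irreducible if the cyclic group that it generates is. Handel and Mosher proved that a finitely generated, fully irreducible subgroup contains a fully irreducible element \cite{HM09,HM20}.\footnote{Finite generation does not appear in the statement in \cite{HM09}, but the proof there needs it.} Horbez removed the hypothesis of finite generation \cite{Hor16}. Versions relative to a free factor system are proved in \cite{HM20} and, for general free products, by Guirardel and Horbez \cite{GH22}.

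These proofs use either unspecified high powers or stationary measures, and they do not say how far into the subgroup one must look. We show that the answer depends on nothing but the rank. For $\Omega\subset\Out(F_n)$, let $\Omega^{\le k}$ be the set of products of at most $k$ elements of $\Omega$.

\begin{theorem}\label{thm:main}
For each $n\ge2$ there exists $K=K(n)$ such that if $\Omega\subset\Out(F_n)$ generates a fully irreducible subgroup, then $\Omega^{\le K}$ contains a fully irreducible element.
\end{theorem}

The set $\Omega$ need not be finite or symmetric, and the element produced is a positive word in $\Omega$. The proof does not use the subgroup theorems of Handel--Mosher and Horbez, which it recovers. We do not treat the relative setting.

\paragraph{The analogy with mapping class groups.} The theorem of Handel and Mosher corresponds to Ivanov's theorem that an infinite irreducible subgroup of a mapping class group contains a pseudo-Anosov element. Theorem~\ref{thm:main} corresponds to the theorem of Mangahas \cite{Man13}, answering a question of Fujiwara, that such an element can be found with uniformly bounded word length in any generating set. See \cite{FK24} for positive words in graph products. In $\Out(F_n)$, related results are known for pairs of Dehn twists. Clay and Pettet produce fully irreducible elements from high powers of a filling pair \cite{CP10}, and Bering gives a uniform power after which a pair generates a free or an abelian group \cite{Ber19}.

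Mangahas relies on subsurface projections and the Behrstock inequality. The subfactor projections of \cite{BF14b} do not detect polynomially growing elements, and we use a counting argument in place of a Behrstock inequality.

\subsection*{Outline of the paper and of the proof of Theorem~\ref{thm:main}}

Section~\ref{sec:prelim} collects what we need from the literature. The proof then has three steps. Step~1 finds a short element of infinite order. Step~2 uses it to find a short element with a filling lamination, and Step~3 uses that one to find a short fully irreducible element. Steps~2 and~3 are two applications of one construction, first in the free splitting complex and then in the free factor complex.

Section~\ref{sec:lox} contains this construction. Its input is an element $\phi$ with a \emph{gauge}, a partially defined Lipschitz pseudometric in which $\phi$ moves at a definite speed. We consider the words $g_1\phi^{m_1}\cdots g_k\phi^{m_k}$. The $g_i$ are chosen by an escape argument modelled on that of Eskin, Mozes and Oh for algebraic varieties \cite{EMO05}. Once all other exponents are fixed, only boundedly many values of $m_i$ give a small reading on the $i$th translate of the gauge, a phenomenon reminiscent of Fathi's theorem on Dehn twists \cite{Fat87}. It follows that every vertex is moved far by some short word. An inequality of Breuillard and Fujiwara \cite{BrF21} then gives a short loxodromic element.

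The gauges for Step~2 are versions of subfactor projection \cite{BF14b} and of the relative twisting of Clay and Pettet \cite{CP12}. Most of the work goes into the gauge for Step~3.

Section~\ref{sec:core} shows that conjugacy classes which are short in two distant free splittings are, with one exception, elliptic in a common free splitting. The nearest result that we know is that of Clay and Uyanik \cite{CU23}, who bound the image in the $\mathcal Z$-factor graph of the trees in which one element is short.

Section~\ref{sec:filling} concerns an element with a filling lamination. Its main result, Proposition~\ref{prop:timing}, says that attracted conjugacy classes in a common proper free factor acquire long legal segments at the same time, up to an error depending only on $n$. Section~\ref{sec:finding} carries out the three steps.

\subsection*{Further results}

The \emph{stable translation length} of an isometry $\phi$ is $\lim_k d(y,\phi^ky)/k$. Proposition~\ref{prop:timing} also gives the following.

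\begin{theorem}\label{thm:translation}
For each $n\ge3$ there exists $\epsilon>0$ such that every fully irreducible element of $\Out(F_n)$ has stable translation length at least $\epsilon$ on the free factor complex.
\end{theorem}

Bestvina and Feighn proved that each of these translation lengths is positive \cite{BF14a}. The uniform bound for the free splitting complex is due to Handel and Mosher \cite{HM25}, who describe the free factor analogues of their estimates as only partly settled \cite{HM26}.

\begin{corollary}\label{cor:applications}
Fix $n\ge3$.
\begin{enumerate}
\item There exists $K'$ such that if $\Omega$ generates a fully irreducible subgroup which is not virtually cyclic, then two elements of $(\Omega\cup\Omega^{-1})^{\le K'}$ freely generate a free semigroup. Hence the exponential growth rates of all such finitely generated subgroups are uniformly bounded away from $1$.
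\item There is a polynomial time algorithm which, given finitely many automorphisms of $F_n$ by their values on a basis, decides whether they generate a fully irreducible subgroup of $\Out(F_n)$.
\end{enumerate}
\end{corollary}

\section{Preliminaries}\label{sec:prelim}

Statements labelled ``Fact'' are taken from the literature. A quantity is \emph{bounded} if it has a bound depending only on $n$ and on the numerical constants in the statement being proved.

\subsection{Free factors}

Conjugacy classes of elements, or simply \emph{classes}, are always nontrivial. A class is \emph{carried} by a subgroup if it has a representative there, and it is \emph{simple} if it is carried by a proper free factor. Two classes are \emph{commensurable} if they have nonzero powers in common. When $\Out(F_n)$ is acting, we identify a free factor with its conjugacy class.

A \emph{free factor system} is the set of conjugacy classes of nontrivial subgroups $A_1,\dots,A_k$, its \emph{components}, in a factorization $F_n=A_1*\cdots*A_k*A'$. It is \emph{proper} unless it is $\{[F_n]\}$. These systems are ordered by inclusion up to conjugacy.

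\begin{fact}[{\cite[Section 2.6]{BFH00}}]\label{fact:ff}\
\begin{enumerate}
\item For free factors $A,B$, the nontrivial groups $A\cap gBg^{-1}$ are free factors of both $A$ and $gBg^{-1}$. They form a free factor system $A\wedge B$, which has at most $n$ components and carries exactly the classes carried by both $A$ and $B$.
\item Every set of classes or of lines is carried by a smallest free factor system, its \emph{support}. The set of lines carried by a free factor system is closed.
\item The sum of $2\rank(A)-1$ over the components $A$ is strictly monotone. So a strictly increasing chain of nonempty proper free factor systems has at most $2n-2$ terms.
\end{enumerate}
\end{fact}

\begin{lemma}\label{lem:chain}
If the classes $c,\phi c,\dots,\phi^{2n}c$ are carried by a proper free factor system, then $c$ is carried by a $\phi$-invariant proper free factor system.
\end{lemma}

\begin{proof}
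Let $\F_j$ be the support of $c,\dots,\phi^jc$. By Fact~\ref{fact:ff}(3), $\F_j=\F_{j+1}$ for some $j<2n$. Then $\phi\F_j$ is contained in $\F_j$, and equality follows from the same fact.
\end{proof}

\subsection{Two hyperbolic graphs}

A \emph{free splitting} is a minimal action of $F_n$ on a simplicial tree, not a point, with trivial edge stabilizers. Its nontrivial vertex stabilizers form a proper free factor system. We ignore vertices of valence two, give each edge length one, and write $\ell_S(c)$ for translation length. The group $\Out(F_n)$ acts on free splittings so that $\ell_{\phi S}(\phi c)=\ell_S(c)$. The connected graph $\FS=\FS(F_n)$ has the free splittings as vertices, two being adjacent when one collapses onto the other.

By a \emph{splitting tree} we mean a cocompact simplicial $F_n$-tree with trivial edge stabilizers and no global fixed point. It represents the vertex of $\FS$ given by its minimal subtree. Its \emph{essential} edges are those in the minimal subtree.

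\begin{lemma}\label{lem:fold}
Let $R\to S$ be an equivariant map of splitting trees which takes each edge to an edge. If $R$ has at most $k$ orbits of essential edges, then $d(R,S)\le2k$ in $\FS$.
\end{lemma}

\begin{proof}
We may assume that $R$ is minimal. If the map is injective then $d(R,S)=0$. Otherwise two edges with a common initial vertex have the same image. They lie in different orbits, because $S$ has trivial edge stabilizers. Folding them equivariantly gives a splitting tree $R'$ which has fewer orbits of edges and still maps to $S$. The tree obtained by folding only their initial halves collapses onto both $R$ and $R'$, so $d(R,R')\le2$. Now use induction.
\end{proof}

For $n\ge3$, let $\Y$ be the graph whose vertices are the simple classes, two being adjacent when some proper free factor carries both. Sending a class to its support is an equivariant quasi-isometry from $\Y$ to the free factor complex. A Lipschitz coarse inverse sends a factor to any class that it carries. An isometry is \emph{loxodromic} if its stable translation length is positive.

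\begin{fact}\label{fact:hyp}
Let $n\ge3$.
\begin{enumerate}
\item The graphs $\FS$ and $\Y$ are Gromov hyperbolic \textup{\cite{HM13,BF14a}}.
\item If $\phi$ is loxodromic on $\FS$, then $\phi$ has a \emph{filling lamination}, meaning an attracting lamination with support $\{[F_n]\}$ \textup{\cite[Theorem 1.1]{HM19}}.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite[Theorem 1.4]{BrF21}}]\label{fact:bochi}
For each connected hyperbolic graph there is an integer $D$ with the following property. Let $\Theta$ be a finite set of isometries such that every vertex is moved more than $D$ by some element of $\Theta$. Then $\Theta\cup\Theta^2$ contains a loxodromic element.
\end{fact}

\subsection{Graphs and folds}

A \emph{core graph} is a finite connected graph with no vertex of valence less than two. Its \emph{natural edges} are the arcs into which it is cut by the vertices of valence at least three. In rank $n\ge2$ there are at most $3n-3$ of them. \emph{Paths} and \emph{circuits} are immersed edge paths and immersed loops. A \emph{marked graph} is a core graph $G$ with $\pi_1G$ identified with $F_n$ up to conjugacy, and we identify classes with circuits in $G$.

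A \emph{graph over $G$} is a finite connected graph with a map to $G$ that takes edges to edges. An example is $B|G$, the core of the cover of $G$ corresponding to a nontrivial free factor $B$.

\begin{lemma}\label{lem:sequence}
For each proper free factor $B$ there is a sequence $\Gamma_0,\dots,\Gamma_N=G$ of core graphs over $G$, each mapping to $G$ by a homotopy equivalence, such that:
\begin{enumerate}
\item The immersion $B|G\to G$ lifts to each $\Gamma_j$, and its image in $\Gamma_0$ is a proper subgraph.
\item $\Gamma_{j+1}$ is obtained from $\Gamma_j$ by identifying two edges with a common initial vertex, and deleting the resulting edge if it has an endpoint of valence one.
\end{enumerate}
\end{lemma}

\begin{proof}
Form $\Gamma_0$ by attaching to $B|G$ subdivided loops that represent a basis of a complementary free factor, and perform Stallings folds \cite{Sta83}. Since the maps are homotopy equivalences, two folded edges have distinct terminal vertices. So at most the folded edge has to be deleted to recover a core graph. The lift of $B|G$ is an immersion, so it misses the deleted edge. The process ends with an immersion of core graphs which is a homotopy equivalence, and hence an isomorphism.
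\end{proof}

\subsection{Relative train tracks}

We use the rotationless outer automorphisms and the completely split relative train track maps, or CTs, of Feighn and Handel \cite{FH11}. They are reviewed in \cite[Section 2]{HM09}. As usual, $f_\#(p)$ is the result of tightening $f(p)$.

\begin{fact}[\cite{FH11,FH18}]\label{fact:ct}\
\begin{enumerate}
\item There exists $\kappa=\kappa(n)\ge1$ such that $\phi^\kappa$ is rotationless for all $\phi\in\Out(F_n)$.
\item A rotationless $\phi$ fixes each of its attracting laminations and is represented by a CT $f\colon G\to G$.
\item Suppose that $\phi$ is rotationless and has no attracting lamination. Then each stratum is a single edge $e$, and either $e$ is fixed or $f(e)=eu$ for a nontrivial closed path $u$ of lower height. A lift of $f$ that fixes a vertex of $\wt G$ and commutes with a nontrivial $a\in F_n$ fixes a point of $\bdy F_n-\{a^{\pm\infty}\}$.
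\end{enumerate}
\end{fact}

The last assertion holds because, in the absence of exponentially growing strata, every fixed vertex of a CT is principal. The lift is therefore principal, and the nonrepelling fixed set of a principal lift is not the pair of endpoints of an axis.

Now suppose that $\phi$ is rotationless and has a filling lamination $\Lambda$. The stratum of $\Lambda$ in a CT $f\colon G\to G$ is then the top stratum $H_r$. Let $\lambda>1$ be its Perron--Frobenius eigenvalue, the \emph{expansion factor} of $\Lambda$, and let $Z=G_{r-1}$. Give the edges of $Z$ length zero. Give the edges of $H_r$ positive lengths with sum $1$, in such a way that $|f(e)|=\lambda|e|$. This defines the length $|\cdot|$ of paths, circuits, and graphs over $G$.

A path or circuit is \emph{legal} if it takes no illegal turn in $H_r$. A class $c$ is \emph{attracted} if $\phi^kc$ converges weakly to $\Lambda$ as $k\to+\infty$.

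\begin{fact}\label{fact:tt}
With this notation:
\begin{enumerate}
\item For each edge $e$ of $H_r$, the path $f(e)$ begins and ends in $H_r$. If $p$ is legal then so is $f_\#(p)$, and no edge of $H_r$ cancels in tightening $f(p)$. Generic leaves of $\Lambda$ are legal and cross every edge of $H_r$, and $f^k_\#(e)$ converges weakly to $\Lambda$.
\item If $\alpha\beta$ is a path, then the segment cancelled between $f_\#(\alpha)$ and $f_\#(\beta)$ has length at most $\lambda$.
\item A circuit that is not attracted either lies in $Z$ or is an iterate of a closed Nielsen path $\rho$, which is unique up to reversal if it exists. No attracted class is carried by a $\phi$-periodic proper free factor.
\item $\lambda\ge\lambda_0$, where $\lambda_0>1$ depends only on $n$.
\end{enumerate}
\end{fact}

For (1) see \cite[Section 5]{BH92} and \cite[Section 3.1]{BFH00}. Item (2) is the bounded cancellation estimate of \cite[Lemma 3.1]{BFH97}: with lengths pulled back by $f$, the domain has total length $\lambda$, and each Stallings fold contributes at most the length that it folds.

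The first sentence of (3) is the weak attraction theorem \cite[Theorem 6.0.1]{BFH00}, together with the fact that an indivisible Nielsen path of height $r$ has an endpoint outside $Z$. For CTs see \cite[Sections 2.4 and 5.1]{HM09} or \cite{HM20}. The second sentence follows from Fact~\ref{fact:ff}(2), because $\Lambda$ fills.

For (4), the expansion factor does not depend on the relative train track \cite[Section 3.3]{BFH00}. By the construction in \cite[Section 5]{BH92}, it is the Perron--Frobenius eigenvalue of an irreducible nonnegative integer matrix with at most $3n-3$ rows. Only finitely many such matrices have eigenvalue at most $2$.

\section{Finding short loxodromic elements}\label{sec:lox}

In this section $n\ge3$, and $\Omega$ generates a fully irreducible subgroup $H$.

\subsection{Escaping from free factors}

\begin{lemma}\label{lem:escape}
For each $N$ there exists $l=l(n,N)$ such that, given classes $a_1,\dots,a_N$ and proper free factors $B_1,\dots,B_N$, there exists $g\in\Omega^{\le l}$ for which no $ga_i$ is carried by any $B_j$. The same holds with $g^{-1}a_i$ in place of $ga_i$.
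\end{lemma}

\begin{proof}
The second statement is the first one applied to $\Omega^{-1}$. For the first, define a \emph{box} to be an $N$-tuple $P=(P_1,\dots,P_N)$ of conjugacy classes of nontrivial free factors, at least one of which is proper. Its \emph{dimension} is $\sum\rank P_i$. It \emph{carries} an $N$-tuple of classes if it does so in each coordinate. Every box has infinite $H$-orbit.

By Fact~\ref{fact:ff}(1), the tuples carried by both of two boxes $P,Q$ are those carried by one of at most $n^N$ boxes, whose coordinates are components of the $P_i\wedge Q_i$. Each of these boxes either equals $P$ or has smaller dimension than $P$, and likewise for $Q$.

Let $\mathbf a=(a_1,\dots,a_N)$. Consider a family $\W$ of at most $w$ boxes, all of dimension at most $d$, of which at most $j$ have dimension $d$. We claim that there is a product $g$ of boundedly many elements of $\Omega$, in terms of $n,N,d,j,w$, such that no box of $\W$ carries $g\mathbf a$. We use lexicographic induction on $(d,j)$, for all $w$ at once.

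If $\W$ is empty take $g=1$. If no box has dimension $d$, replace $(d,j)$ by $(d-1,w)$. Otherwise the boxes of dimension $d$ form a finite nonempty set, which some $s\in\Omega$ fails to preserve. Intersecting the boxes of $\W$ with those of $s^{-1}\W$ gives a family $\W'$ of at most $n^Nw^2$ boxes. A box of dimension $d$ in $\W'$ belongs to both $\W$ and $s^{-1}\W$, so there are fewer than $j$ of these. By induction there is a product $g'$ of bounded length such that no box of $\W'$ carries $g'\mathbf a$. One of $g'$ and $sg'$ then satisfies the claim.

Now apply the claim to the $N^2$ boxes that have some $B_j$ in one coordinate and $F_n$ in the others.
\end{proof}

\subsection{Gauges and the counting argument}

\begin{definition}\label{def:gauge}
Let $Y$ be $\FS$ or $\Y$, let $\phi\in\Out(F_n)$, and let $C\ge1$ be an integer. A \emph{$C$-gauge} for $\phi$ on $Y$ consists of a $\phi$-invariant set $\B$ of vertices, the \emph{blind set}, and a $\phi$-invariant pseudometric $\delta$ on the remaining vertices, such that:
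\begin{enumerate}
\item $\delta(y,y')\le1$ for adjacent $y,y'\notin\B$.
\item $\delta(y,\phi^my)\ge|m|/C$ for all $y\notin\B$ and $m\in\Z$.
\item If $Y=\FS$, some class $a$ is elliptic in every splitting of $\B$. If $Y=\Y$, there is a family $\U$ of at most $n+1$ proper free factors such that every class in $\B$ is carried by a member of $\U$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:lox}
For all $C,l$ there exists $l'=l'(n,C,l)$ such that if some $\phi\in\Omega^{\le l}$ has a $C$-gauge on $Y$, then some element of $\Omega^{\le l'}$ is loxodromic on $Y$.
\end{proposition}

\begin{proof}
Let $D$ be given by Fact~\ref{fact:bochi} for $Y$, and set
$$k=2n(D+1)+1,\qquad M=k(2CD+1)+1.$$
Given $g_1,\dots,g_k\in H$ and $m=(m_1,\dots,m_k)\in\{1,\dots,M\}^k$, write
$$w(m)=g_1\phi^{m_1}\cdots g_k\phi^{m_k}=p_i\,\phi^{m_i}\,q_i,\qquad\text{where}\quad p_i=g_1\phi^{m_1}\cdots\phi^{m_{i-1}}g_i .$$
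Neither $p_i$ nor $q_i$ depends on $m_i$.

\subparagraph{Choosing the $g_i$.} We choose $g_1,\dots,g_k$ in turn, as products of boundedly many elements of $\Omega$, so that:
\begin{itemize}
\item[$(\dagger)$] for every $m$, each vertex of $Y$ lies in $p_i\B$ for at most $2n$ values of $i$.
\end{itemize}

Suppose that $Y=\FS$. For each $m$ and each $J\subset\{1,\dots,i-1\}$ such that the support of $\{p_ja\mid j\in J\}$ is proper, we require that this support not carry $p_ia$. This asks that $g_ia$ avoid at most $n2^kM^k$ proper free factors, so Lemma~\ref{lem:escape} supplies $g_i$. If a splitting lies in $p_i\B$ for all $i\in I$, then the classes $p_ia$, $i\in I$, are elliptic in it. Their supports, taken over the nonempty initial segments of $I$, form a strictly increasing chain of proper free factor systems. Thus $|I|\le2n-2$.

Suppose that $Y=\Y$. For each $m$ and each nonempty set $J$ of indices we construct a family $\U_J$ of at most $(n^2+n)^{|J|}$ proper free factors, each of rank at most $n-|J|$, which together carry every class in $\bigcap_{j\in J}p_j\B$. Put $\U_{\{i\}}=p_i\U$. Assume that $g_1,\dots,g_{i-1}$ have been chosen and that $\U_J$ is defined for $J\subset\{1,\dots,i-1\}$. Pick a class in each member of each of these families, for every $m$. By the second statement of Lemma~\ref{lem:escape}, we can choose $g_i$ so that $p_i\U$ carries none of the classes picked. Let $\U_{J\cup\{i\}}$ consist of the components of $A\wedge B$, for $A\in\U_J$ and $B\in p_i\U$. Each such component has smaller rank than $A$, as required. The family $\U_J$ is empty when $|J|=n$, and $(\dagger)$ follows.

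\subparagraph{Choosing the exponents.} Fix a vertex $y$. Say that $m$ is \emph{$i$-small} if neither $p_i^{-1}y$ nor $p_i^{-1}w(m)y=\phi^{m_i}q_iy$ is in $\B$, and
$$\delta(p_i^{-1}y,\ \phi^{m_i}q_iy)\le D.$$
If two $i$-small vectors differ only in the $i$th coordinate, then that coordinate differs by at most $2CD$, by Definition~\ref{def:gauge}(2). So there are at most $(2CD+1)M^{k-1}$ vectors that are $i$-small. By the choice of $M$, some $m$ is not $i$-small for any $i$.

For this $m$, suppose that a path of length at most $D$ joins $y$ to $w(m)y$. By $(\dagger)$ and the choice of $k$, it misses $p_i\B$ for some $i$. Translating the path by $p_i^{-1}$ and using Definition~\ref{def:gauge}(1), we find that $m$ is $i$-small, a contradiction. Hence $d(y,w(m)y)>D$.

The finite set $\Theta=\{w(m)\}$ does not depend on $y$, and its elements are products of boundedly many elements of $\Omega$. Fact~\ref{fact:bochi} completes the proof.
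\end{proof}

\section{Classes that are short in two distant splittings}\label{sec:core}

\begin{proposition}\label{prop:core}
Let $S,S'$ be free splittings, each with one orbit of edges. Let $\C$ be a finite set of pairwise incommensurable classes with
$$\sum_{c\in\C}\bigl(\ell_S(c)+\ell_{S'}(c)\bigr)\le K.$$
If $d(S,S')>40K+4$, then there is a free splitting in which all but at most one of the members of $\C$ are elliptic.
\end{proposition}

The exception is explained by the boundary components of a surface. Their total length is $2$ in the splitting dual to any essential arc, but they are not all elliptic in any free splitting.

\paragraph{Patterns.} Let $X$ be a compact connected polyhedron with $\pi_1X=F_n$. A \emph{pattern} in $X$ is a finite forest $W$ with a product neighborhood $W\times(-1,1)$. Its dual $F_n$-tree $T(W)$ has trivial edge stabilizers and one orbit of edges for each component of $W$. A component is \emph{essential} unless it separates $X$ and one of its two sides is simply connected. Essential components correspond to orbits of essential edges. We use two observations, for patterns with at least one essential component.
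\begin{itemize}
\item[(P1)] The dual trees of disjoint patterns have distance at most $2$ in $\FS$.
\item[(P2)] Let $X'\subset X$ be a connected subpolyhedron whose inclusion is an isomorphism on $\pi_1$, and which meets the product neighborhood of $W$ in a product. If $W\cap X'$ has at most $k$ essential components, then $d(T(W\cap X'),T(W))\le2k$.
\end{itemize}
For (P1), the union of the two patterns gives a common refinement. For (P2), apply Lemma~\ref{lem:fold} to the map $T(W\cap X')\to T(W)$ induced by inclusion.

\begin{proof}[Proof of Proposition~\ref{prop:core}]
We assume that $S\ne S'$ and that
\begin{itemize}
\item[$(*)$] in every free splitting, at least two members of $\C$ are hyperbolic,
\end{itemize}
and we prove that $d(S,S')\le40K+4$.

\paragraph{Step 1: A complex that displays both splittings.} Let $\K\subset S\times S'$ be Guirardel's core \cite[Main Theorem and Section 8]{Gui05}. For distinct one-edge free splittings, this is an invariant, cocompact, CAT(0) square subcomplex, and its fibers over points of $S$ and of $S'$ are connected. Its hyperplanes are therefore the fibers over midpoints of edges. So the metric on its $1$-skeleton is $d_S+d_{S'}$, and both projections preserve medians.

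Given a nontrivial $c\in F_n$ and a vertex $x_0$ of $\K$, let $x$ be the median of $c^{-1}x_0,x_0,cx_0$. In each of $S,S'$ the projection of $x$ lies on the axis of $c$ if $c$ is hyperbolic. It is the fixed vertex of $c$ if $c$ is elliptic, because neither $c$ nor $c^2$ fixes an edge. Hence $x$ and $cx$ are joined by a path of $\ell_S(c)+\ell_{S'}(c)$ edges.

The group $F_n$ acts freely on the edges and squares of $\K$. Each vertex stabilizer is an intersection of two free factors, so it has finite rank. Equivariantly replace each vertex by a tree on which its stabilizer acts freely and cocompactly. Reattach the edges of $\K$, which we call \emph{main edges}. Reattach each square as an octagon, whose four new sides map to possibly constant paths in these trees. The quotient is a finite complex $X$ with $\pi_1X=F_n$.

The hyperplanes give patterns $W,W'$ in $X$ with dual trees $S,S'$. Each of $W,W'$ is a finite tree which meets every octagon in an arc. The vertices of these two trees are the midpoints of the main edges. The valence of such a vertex is the number of octagon sides attached to the edge, and we call this the \emph{valence} of the edge. Represent the members of $\C$ by loops in the $1$-skeleton that make at most $K$ crossings of main edges in all. Call a main edge \emph{used} if one of these loops crosses it.

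\paragraph{Step 2: A surface attached to a graph.} As long as some unused main edge has valence one, remove its interior and the interior of the adjacent octagon. This ends with a deformation retract $X_1$ of $X$, which contains the loops, and in which every main edge of valence one is used.

A component of $W\cap X_1$ or of $W'\cap X_1$ which is a single point on an unused edge is inessential, by $(*)$. Discard these points, and call the resulting patterns $W_1,W'_1$. All of their leaves and isolated points lie on used edges. So together they have at most $K$ components and at most $K$ leaves. Consequently they have at most $K$ vertices of valence $\ge3$, and the valences of those vertices add up to at most $3K$.

Let $N_1$ be the $1$-skeleton of $X_1$ without the interiors of the unused main edges of valence two. Gluing the octagons of $X_1$ to each other along just those edges gives a compact surface $\Sigma_1$, possibly disconnected. The complex $X_1$ is obtained by attaching $\Sigma_1$ to $N_1$ along $\bdy\Sigma_1$. By the counts above, $W_1\cup W'_1$ meets $N_1$ in at most $2K$ points and meets $\bdy\Sigma_1$ in at most $5K$ points.

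\paragraph{Step 3: A minimal subcomplex.} Let $N\subset N_1$ be a subgraph, and let $\Sigma$ be a union of components of $\Sigma_1$ whose boundaries are attached to $N$. Call $N\cup\Sigma$ \emph{admissible} if it is connected, its inclusion in $X_1$ is an isomorphism on $\pi_1$, and each member of $\C$ is represented by a loop in $N$, of any length. For example, $X_1$ is admissible. Choose an admissible $X_2=N\cup\Sigma$ for which $\Sigma$ has the fewest components, and fix loops in $N$ representing $\C$.

Put $W_2=W_1\cap X_2$ and $W'_2=W'_1\cap X_2$. These are forests, so each of their components meets $N$, and each has at most $2K$ components. Two applications of (P2) give
\begin{equation}\label{eq:six}
d(S,T(W_2))\le6K,\qquad d(S',T(W'_2))\le6K.
\end{equation}
If $\Sigma$ is empty then $W_2$ and $W'_2$ are disjoint, and we are done by (P1).

Otherwise the forest $W_2$ has a leaf. It is the midpoint of an edge $e\subset N$ over which $\bdy\Sigma$ passes exactly once. Let $\Sigma_0$ be the component of $\Sigma$, and $\bdy_0$ the boundary circle of $\Sigma_0$, that contain $e$. Any properly embedded arc in $\Sigma_0$ with both endpoints in the interior of $e$ is a pattern in $X_2$.

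Let $e'$ be a closed subarc of the interior of $e$. Push the complementary arc of $e'$ in $\bdy_0$ slightly into $\Sigma_0$, keeping its endpoints fixed. This gives an arc $\gamma$ that cuts off a thin disc, the \emph{collar}, and that meets $W_2\cup W'_2$ transversely in at most $5K$ points.

\paragraph{Step 4: The arc $\gamma$ is essential.} Suppose not. Then $\gamma$ separates $X_2$ into a side $P$ containing the collar and a side $Q$ containing $e'$, and one of them is simply connected. In each case we contradict the choice of $X_2$.

\subparagraph{Case 1: $Q$ is simply connected.} Then $\pi_1P=F_n$. Collapsing the collar, together with $e-e'$, deformation retracts $P$ onto a union $X'$ of a subgraph of $N$ and of components of $\Sigma-\Sigma_0$. The loop $\bdy_0$ is homotopic to $e'\cup\gamma\subset Q$, so it is nullhomotopic. We may therefore replace each crossing of $e$ by a loop of $\C$ with the path around the rest of $\bdy_0$. The new loops lie in $N$, miss $\gamma$, and are homotopically nontrivial, so they lie in $X'$. Thus $X'$ is admissible, a contradiction.

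\subparagraph{Case 2: $P$ is simply connected.} A loop in $N$ that crosses $e$ lies in $P\cup e'$, whose fundamental group is cyclic and is generated by $\bdy_0$. Since the members of $\C$ are incommensurable, at most one of their loops crosses $e$. By $(*)$, every properly embedded arc in $\Sigma_0$ with endpoints in $e'$ is then inessential. In particular every such arc separates $\Sigma_0$, so $\Sigma_0$ is planar.

Let $\bdy_1,\dots,\bdy_s$ be its other boundary circles. Choose disjoint arcs $\gamma_1,\dots,\gamma_s$ with endpoints in $e'$, disjoint from $\gamma$, that cut off disjoint annuli around $\bdy_1,\dots,\bdy_s$. Each $\gamma_i$ separates $X_2$. Let $Q_i$ be the side containing the $i$th annulus. What remains of $X_2$ after removing the $Q_i$ is the union of $P$ and a disc along $\gamma$, which is simply connected. So $F_n$ is the free product of the groups $\pi_1Q_i$. As each $\gamma_i$ is inessential, exactly one of these groups is nontrivial, say $\pi_1Q_1$.

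Collapsing its annulus deformation retracts $Q_1$ onto a union $X'$ of a subgraph of $N$ and of components of $\Sigma-\Sigma_0$. The loops $\bdy_2,\dots,\bdy_s$ are nullhomotopic, so $\bdy_0$ is freely homotopic to $\bdy_1^{\pm1}$. If a loop of $\C$ crosses $e$, we may therefore replace it by a power of $\bdy_1$. All of the loops now miss the $\gamma_i$ and are homotopically nontrivial, so they lie in $X'$. Again $X'$ is admissible, a contradiction.

\paragraph{Step 5: The distance estimate.} Slit $X_2$ open along an initial subarc of $\gamma$ that contains all points of $\gamma\cap(W_2\cup W'_2)$, by removing a thin open neighborhood of that subarc. The result $X_3$ is a deformation retract of $X_2$. The pattern $W_2\cap X_3$ has at most $2K+5K$ components. It is disjoint from the arc $\gamma\cap X_3$, whose dual tree is $T(\gamma)$. By (P2) and (P1), $d(T(W_2),T(\gamma))\le14K+2$, and the same holds for $W'_2$. With \eqref{eq:six}, this gives $d(S,S')\le40K+4$.
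\end{proof}

\section{Uniform attraction to a filling lamination}\label{sec:filling}

In this section $n\ge2$, and we make the following assumption.
\begin{description}
\item[Standing Assumption:] $\phi\in\Out(F_n)$ is rotationless and has a filling lamination $\Lambda$ with expansion factor $\lambda\ge200n^2$.
\end{description}
By Facts~\ref{fact:ct}(1) and~\ref{fact:tt}(4), every element with a filling lamination has a bounded positive power that satisfies this assumption. Fix a CT $f\colon G\to G$ for $\phi$, with the notation of Fact~\ref{fact:tt}. No constant below depends on $\phi$ or on $f$.

Every natural edge of $G$ is legal, since it either lies in $Z$ or is crossed by a generic leaf. Take a natural edge of greatest length, and let $E$ be the path obtained by deleting its initial and terminal edges in $Z$. Then $1/(3n)\le|E|\le1$. Let $S_0$ be the one-edge splitting dual to this natural edge. Thus $\ell_{S_0}(c)$ counts the crossings of $E$ by $c$, and $\ell_{S_0}(c)\le3n|c|$.

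A circuit is \emph{long} if it has a legal subpath of length at least $13$ that goes at most once around it. Copies of a path may have either orientation, and subpaths are called \emph{disjoint} if they do not overlap in an edge.

\subsection{Tiles and free splittings}

\begin{lemma}\label{lem:growth}
There exists $q$ with $1\le q\le2n+1$ such that the following hold, where $u_k=f^{qk}_\#(E)$.
\begin{enumerate}
\item If $p$ is a legal path with $|p|\ge7$, then $f^j_\#(p)$ contains $E$ for some $0\le j\le2n$.
\item $u_1$ contains three disjoint copies of $E$, and so $u_{k+1}$ contains three disjoint copies of $u_k$.
\item If $c$ is long, then $\phi^kc$ is long and $|\phi^kc|\ge\lambda^k$ for all $k\ge0$. Also, there exists $0\le j\le2n$ such that $\phi^{j+qk}c$ contains $u_k$ for all $k\ge0$.
\item A class $c$ is attracted if and only if $\phi^kc$ is long for some $k$.
\end{enumerate}
\end{lemma}

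\begin{proof}
(1) Write $p=p_1p_2p_3$ with $1\le|p_1|,|p_3|<2$. Then $|p_2|>3$, so $p_2$ crosses some edge of $H_r$ at least three times, and hence has a subpath $ewe$ with $e$ an oriented edge of $H_r$. The circuit $c=ew$ is legal, so it is attracted. By Lemma~\ref{lem:chain} and Fact~\ref{fact:tt}(3), some $\phi^jc$ with $j\le2n$ is hyperbolic in $S_0$. So $f^j_\#(ewe)$ contains an edge of $E\cap H_r$. In $f^j_\#(p)$ this edge is preceded and followed by paths of length at least $1$. The interior vertices of $E$ have valence two, so $f^j_\#(p)$ contains all of $E$.

(2) We have $|f_\#(E)|\ge\lambda/(3n)\ge8(4n+3)$. So $f_\#(E)$ has $4n+3$ disjoint subpaths of length at least $7$ that begin and end in $H_r$. Three of them share a value of $j$ in (1). Take $q=j+1$.

(3) Let $p$ be a legal subpath of $c$ with $|p|\ge13$. Remove a segment of length in $[2,3)$ from each end, leaving a path $p'$ that begins and ends in $H_r$ and has $|p'|\ge7$. By Fact~\ref{fact:tt}(2), the $i$th application of $f_\#$ cancels length at most $\lambda$ from each end of what remains of $p$. This corresponds to length $\lambda^{1-i}$ in $p$, and $\sum_{i\ge1}\lambda^{1-i}<2$. Hence $f^k_\#(p')$ is a subpath of $\phi^kc$ for all $k$. Its length is at least $7\lambda^k$, and (1) applies to $p'$.

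(4) By the proof of (3), the iterates of a long circuit contain the iterates of an edge of $H_r$, so it is attracted. Conversely, some iterate of an attracted circuit contains a leaf segment of length at least $13$. That iterate is long, unless the segment goes more than once around it. In that case it is legal and has positive length, so a further iterate is long.
\end{proof}

Choose a lift $\wt E\subset\wt G$ of $E$ and a lift $h$ of $f^q$ with $\wt E\subset h_\#(\wt E)$. Let $\Phi$ be the automorphism determined by $h\circ a=\Phi(a)\circ h$ for $a\in F_n$. The paths $\tilde u_k=h^k_\#(\wt E)$ are nested lifts of the $u_k$. Put
$$D_k=\{a\in F_n\mid a\wt E\subset\tilde u_k\}.$$

\begin{lemma}\label{lem:returns}
No proper free factor contains $D_n$.
\end{lemma}

\begin{proof}
Let $A_k$ be the smallest free factor containing $D_k$. Since $D_k\cup\Phi(D_k)\subset D_{k+1}$, both $A_k$ and $\Phi(A_k)$ lie in $A_{k+1}$. Among three disjoint translates of $\wt E$ in $\tilde u_1$, two are coherently oriented, say $a\wt E$ and $a'\wt E$. Then $a'a^{-1}\in A_1$ is represented by a legal circuit crossing $E$, so it is attracted.

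Comparing ranks, $A_k=A_{k+1}$ for some $1\le k\le n$, and then $\Phi(A_k)=A_k$. So $A_k$ is $\phi$-periodic and carries an attracted class. By Fact~\ref{fact:tt}(3), $A_k=F_n$.
\end{proof}

\begin{lemma}\label{lem:force}
If $d(S,S_0)\le d$, then every circuit that contains $u_{nd}$ is hyperbolic in $S$.
\end{lemma}

\begin{proof}
Say that a path in $\wt G$ \emph{forces} an edge $e$ of a free splitting if every element whose axis in $\wt G$ contains the path is hyperbolic in that splitting, with axis containing $e$. The path $\tilde u_0$ forces an edge of $S_0$. If $R$ collapses onto $S$, then a path forces an edge of $S$ exactly when it forces the corresponding edge of $R$. By induction on $d$, it therefore suffices to prove the following: if $\tilde u_k$ forces an edge $e$ of $R$, then $\tilde u_{k+n}$ forces an edge in every orbit of edges of $R$.

For each $a\in\Phi^k(D_n)$, the path $\tilde u_{k+n}$ contains $a\tilde u_k$, so it forces $ae$. Axes are convex, so it forces every edge in the convex hull $J$ of these edges. Note that $e\subset J$, since $1\in D_n$. Suppose that $J$ misses some orbit of edges. Collapsing all the other orbits gives a free splitting in which $J$ maps to a vertex. Each $a\in\Phi^k(D_n)$ fixes this vertex, because $e$ and $ae$ both lie in $J$. So $\Phi^k(D_n)$ lies in a proper free factor, contrary to Lemma~\ref{lem:returns}.
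\end{proof}

Apart from the value of the constant, the next corollary is the lower bound of Handel and Mosher \cite{HM25}. Lemmas~\ref{lem:returns} and~\ref{lem:force} are close in spirit to their use of filling paths.

\begin{corollary}\label{cor:speed}
For all $S\in\FS$ and $m\in\Z$ we have $d(S,\phi^mS)\ge|m|/(2n^2+n)$.
\end{corollary}

\begin{proof}
By Fact~\ref{fact:tt}(3), the classes that are not attracted lie, in homology, in finitely many proper subspaces. So some primitive class $b$ is attracted, and we may assume that it is long. Let $S_1$ be a splitting in which $b$ is elliptic. By Lemmas~\ref{lem:growth}(3) and~\ref{lem:force}, $d(S_0,\phi^{j+qnd}S_1)>d$ for all $d$. Hence the stable translation length $\tau$ of $\phi$ is at least $1/(qn)$. Finally, $d(S,\phi^mS)\ge|m|\tau$.
\end{proof}

\begin{lemma}\label{lem:small}
For each $K$ there exists $k=k(n,K)$ with the following property. If $\Gamma$ is a graph over $G$ with $|\Gamma|\le K$, and if the image of $\pi_1\Gamma$ lies in a proper free factor, then $u_k$ does not lift to $\Gamma$.
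\end{lemma}

\begin{proof}
Let $d=\lceil6n(K+2)\rceil+2$. Choose $k$ so that $k-1\ge nd$ and $3^{k-1}/(3n)>K$. Then $|u_{k-1}|>K$. Suppose that $u_k$ lifts to $\Gamma$.

Replace $\Gamma$ by its image in the cover of $G$ corresponding to the given free factor. Now $\Gamma$ is immersed in $G$, and $B=\pi_1\Gamma$ is trivial or a proper free factor. A path in a tree is embedded, so $\Gamma$ is not a tree. For the same reason, the lift of $u_k$ lies in the core $B|G$ of $\Gamma$, apart from initial and terminal segments of length at most $K$. The middle one of three disjoint copies of $u_{k-1}$ therefore lies in $B|G$, where it extends to a circuit. By Lemma~\ref{lem:force}, $B$ is not elliptic in any splitting within distance $d$ of $S_0$.

On the other hand, let $\Gamma'$ be the last graph of Lemma~\ref{lem:sequence} in which the image of $B|G$ is a proper subgraph. Either $\Gamma'=G$, or $B|G$ maps onto the next graph. In both cases $|\Gamma'|\le K+2$. Hence some edge $e$ of $E\cap H_r$ has at most $3n(K+2)$ preimages in $\Gamma'$. Collapsing all edges that do not lie over $e$, in both $\wt\Gamma'$ and $\wt G$, gives a map to $S_0$ to which Lemma~\ref{lem:fold} applies. So $d(\wt\Gamma',S_0)\le d-1$. But $B$ is elliptic in a collapse of $\wt\Gamma'$, a contradiction.
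\end{proof}

\subsection{Circuits and free factors with few illegal turns}

The next lemma says that an attracted circuit cannot imitate a concatenation of Nielsen paths for more than a bounded time. This is where Section~\ref{sec:core} is used.

\begin{lemma}\label{lem:circuit}
For each $K$ there exists $m=m(n,K)$ such that if an attracted circuit $c$ is a concatenation of at most $K$ legal paths, then $\phi^mc$ is long.
\end{lemma}

\begin{proof}
Put $K_1=2(4n+2)\cdot39nK$. Choose an integer $m'>(2n^2+n)(40K_1+4)$, and let $m=m'+4n+1$. Suppose that $\phi^mc$ is not long. For $0\le i\le m$, the circuit $\phi^ic$ is then a concatenation of at most $K$ legal paths and is not long. So $|\phi^ic|\le13K$ and $\ell_{S_0}(\phi^ic)\le39nK$.

Let $\C=\{\phi^ic\mid0\le i\le4n+1\}$. These classes are pairwise incommensurable, for otherwise $c$ would be periodic, contrary to Lemma~\ref{lem:growth}. Their lengths in $S_0$ and in $\phi^{-m'}S_0$ add up to at most $K_1$. By Corollary~\ref{cor:speed}, these two splittings are at distance more than $40K_1+4$. Proposition~\ref{prop:core} gives a splitting in which all but at most one of the $4n+2$ classes are elliptic, and hence $2n+1$ consecutive ones are. By Lemma~\ref{lem:chain}, $c$ is carried by an invariant proper free factor system. This contradicts Fact~\ref{fact:tt}(3).
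\end{proof}

Say that a proper free factor $B$ has \emph{complexity at most $K$} if it is, up to conjugacy, the image on $\pi_1$ of a map to $G$ from a connected graph with at most $K$ edges, each edge being sent to a legal or constant path. In that case $\phi B$ also has complexity at most $K$.

\begin{lemma}\label{lem:factor}
For each $K$ there exists $m=m(n,K)$ such that if an attracted class $b$ is carried by a proper free factor $B$ of complexity at most $K$, then $\phi^mb$ is long.
\end{lemma}

\begin{proof}
We first show that $B|G$ can be cut into at most $K'=2K+3n$ legal arcs whose interior vertices have valence two. Lift the given legal paths to the cover corresponding to $B$. They cover the core $B|G$, and each meets it in at most one subpath. If a valence two vertex of $B|G$ has an illegal turn in $H_r$, then none of these subpaths passes through it, so one of them ends there. There are thus at most $2K$ such vertices. Cut at these and at the vertices of higher valence, or at an arbitrary vertex if there are none. The same conclusion holds for $(\phi^tB)|G$ for every $t\ge0$.

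Next, $B$ carries an attracted circuit $c$ that is a concatenation of boundedly many legal paths. If $B$ has rank one, take a generator. Otherwise choose an edge of $B|G$ over $H_r$, which exists because $b$ is attracted. Two incommensurable circuits of $B|G$ pass through this edge. We may take them to cross each natural edge a bounded number of times, since there are only finitely many homeomorphism types for $B|G$. They remain incommensurable in $F_n$, because $B$ is malnormal. By Fact~\ref{fact:tt}(3), one of them is attracted.

Let $k$ be given by Lemma~\ref{lem:small} for the constant $13K'$. By Lemmas~\ref{lem:circuit} and~\ref{lem:growth}(3), $\phi^tc$ contains $u_k$ for some bounded $t\ge0$. Hence $(\phi^tB)|G$ has length more than $13K'$, and one of its legal arcs has length more than $13$.

If $\phi^tb$ crosses that arc, then it is long. This always happens when $B$ has rank one. Otherwise the image of $\phi^tb$ in $(\phi^tB)|G$ is a proper connected subgraph made of at most $K'$ legal arcs. So $\phi^tb$ is carried by a free factor of smaller rank and of complexity at most $K'$. Induction on the rank of $B$, for all $K$ at once, finishes the proof.
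\end{proof}

\subsection{Attraction times}

For an attracted class $b$, define
$$t(b)=\min\{k\in\Z\mid\phi^kb\text{ is long}\}.$$
By Lemma~\ref{lem:growth} this set is nonempty, and it is bounded below because $|b|\ge\lambda^k$ whenever $k\ge0$ and $\phi^{-k}b$ is long. Clearly $t(\phi b)=t(b)-1$.

\begin{proposition}\label{prop:timing}
There exists $C=C(n)$ such that if attracted classes $b,b'$ are carried by a common proper free factor $B$, then $|t(b)-t(b')|\le C$.
\end{proposition}

The tension between legal and illegal segments in a free factor is a theme of \cite{BF14a}. The device used below, of stopping a fold sequence just as its natural edges become short, is adapted from the final proposition of \cite{HM09}.

\begin{proof}
By symmetry, it suffices to assume that $b$ is long and to show that a bounded iterate of $b'$ is long. Let $k$ be given by Lemma~\ref{lem:small} for the constant $39n+2$. By Lemma~\ref{lem:growth}(3), after applying a bounded power of $\phi$ to $B$, $b$ and $b'$, we may assume that $b$ contains a copy $\sigma$ of $u_k$. We may also assume that $b'$ is not long.

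Take the sequence $\Gamma_0,\dots,\Gamma_N$ of Lemma~\ref{lem:sequence} for $B$. Through $B|G$, both $\sigma$ and $b'$ lift to every $\Gamma_j$. We claim that some graph $\Gamma$ in the sequence has the following properties:
\begin{itemize}
\item[(a)] $|\Gamma|\le39n+2$.
\item[(b)] $\Gamma$ can be cut into at most $3n+2$ arcs whose interior vertices have valence two, each of which maps to a legal path in $G$.
\item[(c)] One of $\sigma,b'$ misses an edge of $\Gamma$.
\end{itemize}
If every $\Gamma_j$ satisfies (c), take $\Gamma=G$. Otherwise let $\Gamma_j$ be the first graph that does not, so $j\ge1$. Since $\sigma$ crosses every edge of $\Gamma_j$, it passes through every valence two vertex other than its own endpoints. So at all but at most two of the valence two vertices, the image turn in $G$ is nondegenerate and is allowed in a legal path. Thus $\Gamma_j$ is cut into at most $3n-1$ legal arcs. The circuit $b'$ crosses each of them and is not long, so $|\Gamma_j|\le39n$. The passage from $\Gamma_{j-1}$ to $\Gamma_j$ affects at most three vertices and reduces the length by at most $2$. Hence $\Gamma=\Gamma_{j-1}$ satisfies (a), (b) and (c).

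A proper connected subgraph of the core graph $\Gamma$ has a fundamental group which is trivial or a proper free factor. So by (a) and the choice of $k$, the path $\sigma$ crosses every edge of $\Gamma$. By (c), the image of $b'$ is a proper subgraph, and it is a union of arcs as in (b). Thus $b'$ is carried by a proper free factor of complexity at most $3n+2$, and Lemma~\ref{lem:factor} applies.
\end{proof}

\begin{corollary}\label{cor:gauge}
If $n\ge3$ then $\phi$ has a $C$-gauge on $\Y$, with $C=C(n)$, whose blind set consists of the simple classes that are not attracted.
\end{corollary}

\begin{proof}
Put $\delta(b,b')=|t(b)-t(b')|/C$, where $C$ is a positive integer satisfying Proposition~\ref{prop:timing}. Items (1) and (2) of Definition~\ref{def:gauge} follow. Let $\U$ consist of the fundamental groups of the noncontractible components of $Z$, together with a proper free factor carrying $\rho$ if $\rho$ exists and is simple. Item (3) follows from Fact~\ref{fact:tt}(3).
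\end{proof}

\section{Finding short fully irreducible elements}\label{sec:finding}

\subsection{The proof of Theorem~\ref{thm:main}}

Let $\Omega$ generate a fully irreducible subgroup $H$. Call an element \emph{short} if it lies in $\Omega^{\le l}$ for some $l$ depending only on $n$.

\paragraph{Step 1:} There is a short rotationless element of infinite order.

\medskip
Let $N=|\GL_n(\Z/3)|$. The kernel of $\Out(F_n)\to\GL_n(\Z/3)$ is torsion free \cite{BT68}. Suppose that every $s\in\Omega$ has finite order. Then $s^{-1}=s^{N-1}$. The group $H$ is infinite, so the ball of radius $N$ for $\Omega\cup\Omega^{-1}$ has more than $N$ elements. Two of them have the same image in $\GL_n(\Z/3)$, and their quotient is an element of infinite order in $\Omega^{\le2N^2}$. So in all cases there is a short element of infinite order. Now apply Fact~\ref{fact:ct}(1).

When $n=2$ we can finish at once. Here $\Out(F_2)=\GL_2(\Z)$, conjugacy classes of proper free factors correspond to rational lines, and any element whose trace has absolute value at least $3$ is fully irreducible. Let $\phi$ be short and of infinite order. Either $\phi^2$ has such a trace, or $\phi^4=I+U$ with $U\ne0$ and $U^2=0$. In the second case some $s\in\Omega$ moves the line $\ker U$, so $\tr(Us)\ne0$. Then $\tr(\phi^{4m}s)=\tr(s)+m\tr(Us)$ has absolute value at least $3$ for some $0\le m\le5$. From now on $n\ge3$.

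\paragraph{Step 2:} There is a short element with a filling lamination.

\medskip
Let $\phi$ be the element from Step~1. By Proposition~\ref{prop:lox} and Fact~\ref{fact:hyp}(2), it suffices to find a $C$-gauge for $\phi$ on $\FS$, with $C$ depending only on $n$.

\subparagraph{Case 1: $\phi$ has an attracting lamination.} Its support is a single $\phi$-invariant free factor $A$ of rank at least two, possibly $F_n$ itself \cite[Section 3.2]{BFH00}. The restriction $\phi|A\in\Out(A)$ has a filling lamination. Let $\B$ be the set of splittings in which $A$ is elliptic. For $S\notin\B$ let $S_A$ be the minimal $A$-subtree, and put
$$\delta(S,S')=d_{\FS(A)}(S_A,S'_A).$$
A collapse map restricts to a collapse map of minimal $A$-subtrees, which gives item (1) of Definition~\ref{def:gauge}. Applying Corollary~\ref{cor:speed} to a bounded power of $\phi|A$ bounds its stable translation length on $\FS(A)$ from below, which gives item (2). In item (3), take any class carried by $A$.

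\subparagraph{Case 2: $\phi$ has no attracting lamination.} Take a CT $f\colon G\to G$, and let $e$ be the lowest edge that is not fixed. By Fact~\ref{fact:ct}(3), $f(e)=eu$ for a nontrivial closed path $u$ made of fixed edges. Lift $e$ to an edge $\tilde e$ with terminal vertex $\tilde v$. Let $a\in F_n$ be such that the lift of $u$ starting at $\tilde v$ ends at $a\tilde v$.

The lift $\tilde f$ that fixes $\tilde v$ also fixes $a\tilde v$, so it commutes with $a$. The lift that fixes the initial vertex of $\tilde e$ sends $\tilde v$ to $a\tilde v$, so it equals $a\tilde f$. Let $\Phi$ be the automorphism corresponding to $\tilde f$. Applying Fact~\ref{fact:ct}(3) to the two lifts gives $\xi_0,\xi_1\in\bdy F_n-\{a^{\pm\infty}\}$ with
\begin{equation}\label{eq:twist}
\Phi(a)=a,\qquad\Phi(\xi_0)=\xi_0,\qquad\Phi(\xi_1)=a^{-1}\xi_1 .
\end{equation}

Let $\B$ be the set of splittings in which $a$ is elliptic. For $S\notin\B$, parameterize the axis of $a$ at constant speed so that $a$ translates by $+1$. Each edge of $S$ divides $\bdy F_n$ into two clopen sets, so a point $\xi\ne a^{\pm\infty}$ determines a vertex of the axis, namely the one which is on the same side as $\xi$ of every edge of the axis. Let $x_S(\xi)$ be the parameter of this vertex, and put
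$$\theta(S)=x_S(\xi_1)-x_S(\xi_0),\qquad\delta(S,S')=|\theta(S)-\theta(S')|.$$
By \eqref{eq:twist},
$$\theta(S)=x_{\phi S}(\Phi\xi_1)-x_{\phi S}(\Phi\xi_0)=\theta(\phi S)-1,$$
so $\delta$ is $\phi$-invariant and $\delta(S,\phi^mS)=|m|$. A collapse $R\to S$ with $S\notin\B$ induces a nondecreasing map of axes, which commutes with translation by $1$ and takes $x_R(\xi)$ to $x_S(\xi)$. Such a map changes the difference of two numbers by at most $1$, so $\delta(R,S)\le1$. Thus $(\B,\delta)$ is a $1$-gauge.

\paragraph{Step 3:} There is a short fully irreducible element.

\medskip
A bounded power of the element from Step~2 satisfies the Standing Assumption of Section~\ref{sec:filling}. By Corollary~\ref{cor:gauge} and Proposition~\ref{prop:lox}, some short element $\psi$ is loxodromic on $\Y$. The classes carried by a proper free factor form a set of diameter at most one in $\Y$, so no positive power of $\psi$ fixes such a factor. This proves Theorem~\ref{thm:main}. \qed

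\subsection{Proofs of the further results}

\begin{proof}[Proof of Theorem~\ref{thm:translation}]
A fully irreducible element has a filling lamination \cite{BFH97}, so after passing to a bounded power we may apply Corollary~\ref{cor:gauge}. The subgraph $Z$ carries no circuit, since it would otherwise define an invariant nonempty proper free factor system. If $\rho$ exists it is not simple, since its support is invariant. By Fact~\ref{fact:tt}(3), the blind set is empty. Hence $d(y,\phi^my)\ge\delta(y,\phi^my)\ge|m|/C$ in $\Y$, which is equivariantly quasi-isometric to the free factor complex.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:applications}]
(1) Let $\phi\in\Omega^{\le K}$ be fully irreducible. It is a loxodromic WPD element for the action on the free factor complex \cite[Theorem 9.3]{BF14a}, so the stabilizer of its pair of endpoints is virtually cyclic. Some $s\in\Omega$ therefore moves this pair. In a hyperbolic space, suppose that two loxodromic elements have different pairs of endpoints, and have translation lengths above a threshold depending only on the hyperbolicity constant. Then, after possibly inverting one or both, they freely generate a free semigroup \cite[Proposition 11.1]{BrF21}. By Theorem~\ref{thm:translation}, this applies to $\phi^j$ and $s\phi^js^{-1}$ for a bounded $j$.

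(2) For fixed $n$, the set $\Omega^{\le K(n)}$ has polynomially many elements, each of polynomial size. Test each one with Kapovich's algorithm, which in fixed rank decides full irreducibility of an element in polynomial time \cite{Kap19}. By Theorem~\ref{thm:main}, the subgroup is fully irreducible exactly when one of the tests succeeds.
\end{proof}

\end{document}
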